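# Generic blow-up of radially decreasing solutions of the Keller–Segel system in dimensions $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension $d\ge3$, the explicit self-similar solution of Brenner, Constantin, Kadanoff, Schenkel and Venkataramani is the generic singularity of radially nonincreasing, finite-mass solutions of the parabolic–elliptic Keller–Segel system. It occurs on an open dense subset of the blow-up data. For multiples of a log-concave datum, it occurs at every blow-up amplitude except the smallest. We also answer two questions recorded by Chabi and Souplet: nonconstant radially nonincreasing solutions blow up only at the origin, and time-monotone ones blow up with type I.

## 1. Introduction

Let $d\ge3$ and consider nonnegative radial solutions of
$$u_t=\Delta u-\nabla\cdot(u\nabla v),\qquad -\Delta v=u\quad\text{in }\mathbb R^d,\qquad u(\cdot,0)=u_0,\tag{1.1}$$
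with maximal existence time $T$. Brenner et al. [4] found the solution
$$u_T(x,t)=\frac{4(d-2)\,\bigl(2d(T-t)+|x|^2\bigr)}{\bigl(2(d-2)(T-t)+|x|^2\bigr)^2}.$$
Their simulations single it out as the stable self-similar mechanism of collapse. We call a blow-up **fundamental** if $u/u_T\to1$ as $(x,t)\to(0,T)$, and **exceptional** otherwise. The problem is to decide whether fundamental blow-up is typical for data that are not close to $u_T$.

### Previous results

- For $3\le d\le9$ there are infinitely many self-similar profiles [4, 12]. For $d\ge11$ there is type II blow-up by concentration of a steady state [13, 18].
- For $3\le d\le 9$, radially nonincreasing finite-mass solutions blow up with type I [19], and are therefore asymptotically self-similar [9]. The strongest general result is due to Chabi and Souplet [5]. In these dimensions $u$ is asymptotic, as $(x,t)\to(0,T)$, to *some* nonconstant self-similar solution. The profile is not identified. Guerra and Peletier [11] narrowed down the possible profiles for special data in a ball.
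- For radially nonincreasing finite-mass solutions in any dimension $d\geq 3$, one has $u\le C|x|^{-2}$ [20], and $\lim_{x\to0}|x|^2u(x,T)$ exists [2].
- Convergence to $u_T$ is known perturbatively. For $d=3$, radial stability was proved in [10, 7] and nonradial stability in [15]. For $d\ge4$, the stability theorem of Collot and Zhang [7] is conditional on a spectral property. Other profiles are stable in finite codimension [7, 14].

To my knowledge, no genericity result was known in any dimension $d\ge3$.

### New results

Let $X$ be the set of nonzero, nonnegative radial functions in $L^1\cap L^\infty(\mathbb R^d)$, with the norm of that space. Let $X_\downarrow$ consist of its radially nonincreasing elements. Write $f\preceq g$ if $\int_{B_r}f\le\int_{B_r}g$ for all $r$. Split
$$X_\downarrow=\mathcal G\cup\mathcal F\cup\mathcal E$$
according to whether the solution is global, blows up fundamentally, or blows up exceptionally.

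**Theorem A.** *Let $d\ge3$.*

1. *$\mathcal G$ and $\mathcal F$ are open in $X_\downarrow$, and $\mathcal E\subset\overline{\mathcal F}$. In particular, $\mathcal E$ is closed and nowhere dense.*
2. *Every subset of $\mathcal E$ that is totally ordered by $\preceq$ is at most countable.*
3. *For each $\varphi\in X_\downarrow$ there is $\lambda^*\in(0,\infty)$ such that $\lambda\varphi\in\mathcal G$ exactly for $0<\lambda<\lambda^*$, and $\lambda^*\varphi\in\mathcal E$. If $r\mapsto r^{2-d}\int_{B_r}\varphi$ has $N<\infty$ local maximum points, then $\lambda\varphi\in\mathcal E$ for at most $N$ values of $\lambda$.*
4. *If $\varphi\in X_\downarrow$ is log-concave, for example a Gaussian or the indicator of a ball, then $\lambda\varphi\in\mathcal F$ for every $\lambda>\lambda^*$.*

The next theorem needs no monotonicity.

**Theorem B.** *Let $d\ge3$ and $u_0\in X$.*

1. *Either $T\le C_d\|u_0\|_1^{2/(d-2)}$, or $T=\infty$ and $\|u(t)\|_\infty\to0$.*
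2. *The data with fundamental blow-up form an open subset of $X$. For such data there is $\delta>0$ with*
$$u(x,t)=\Bigl(1+O\bigl((|x|^2+T-t)^\delta\bigr)\Bigr)u_T(x,t)\quad\text{near }(0,T).\tag{1.2}$$

The third theorem needs no finite mass. Put
$$M(r,t)=\int_0^ru(\xi,t)\,\xi^{d-1}d\xi,\qquad w=r^{-d}M,\qquad m=r^2w .$$

**Theorem C.** *Let $d\ge3$. Let $u_0\in L^\infty(\mathbb R^d)$ be nonnegative, radially nonincreasing and nonconstant, with $T<\infty$.*

1. *The origin is the only blow-up point.*
2. *There are $C,\delta>0$ such that $m\le4+Cr^{2\delta}$ near $(0,T)$.*
3. *If $w_t\ge0$, then the blow-up is fundamental, and in particular of type I.*

*Parts 2 and 3 also hold for bounded, nonnegative, radially nonincreasing data in a ball, with zero flux and $v=0$ on the boundary.*

Part 1 answers the question in [5, Remark 3.1(i)]. Part 3 answers the question in [5, Remark 3.1(ii)], which was open for $d\ge10$. The constant $4$ in part 2 is optimal, as $u_T$ shows. Section 7 also proves the spectral hypothesis of [7] for all $d$.

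Theorem A cannot extend to all radial data, because the collapsing ring of [6] is also radially stable. We make no genericity claim outside $X_\downarrow$.

### Method

We start from the principle that Mao and Wang [16] developed for the Jäger–Luckhaus model on the disk: an unstable equilibrium is a sharp threshold in the order $\preceq$. They detect the threshold through a Riccati inequality for the moment against the positive adjoint eigenfunction.

We apply this principle to three equilibria of (1.1) in similarity variables. For the constant profile and the profile of $u_T$, the Riccati inequality leads to Theorems C(1) and B(1). The third equilibrium is the singular state $2(d-2)|x|^{-2}$, that is, $m\equiv2$. It is a local threshold that selects the blow-up profile (Theorem 8).

The proof of Theorem 8 uses a new ingredient: the slope of $1/w$ as a function of $r^2/2$ solves an equation of Fisher–KPP type. The count of exceptional data is modelled on the work of Matano and Merle [17] on the semilinear heat equation.

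## 2. Preliminaries

For bounded nonnegative radial data, the maximal classical solution exists and is unique. It is bounded on $[0,\tau]$ for every $\tau<T$, and unbounded if $T<\infty$. Nonnegativity, radial monotonicity and mass are preserved [5, 20]. We have
$$w_t=w_{rr}+\frac{d+1}rw_r+uw,\qquad u=dw+rw_r,\tag{2.1}$$
$$m_t=m_{rr}+\frac{d-3+m}{r}m_r+(d-2)w\,(m-2).\tag{2.2}$$
We regard $w$ as a radial function on $\mathbb R^{d+2}$, and from now on $\Delta$ is the Laplacian of that space. The function $w$ is smooth and positive for $0<t<T$. We use three standard facts.

**(F1) Regularity.** Where $w$ is locally bounded, interior parabolic estimates bound all its derivatives. If $u_0\in X$, then $w\le\mu r^{-d}$ with $\mu=M(\infty,0)$. Hence, if $T<\infty$, $w$ extends smoothly to $\{r>0,\ t=T\}$.

Moreover $rw\le\mu^{1/d}w^{1-1/d}$, so the interior gradient estimate controls $u=dw+rw_r$ in terms of $\sup w$. Thus $w$ is unbounded if $T<\infty$, and $\|w(t)\|_\infty\to0$ implies $\|u(t)\|_\infty\to0$.

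**(F2) Comparison.** The difference $D=\tilde w-w$ of two solutions satisfies
$$D_t=\Delta D+r\tilde wD_r+(u+d\tilde w)D .$$
So the order $\preceq$ is preserved and the strong comparison principle holds. On $[0,\tau]$ with $\tau<T$, we have $\|D(t)\|_\infty\le e^{Ct}\|D(0)\|_\infty$ as long as $\|D\|_\infty\le1$. Hence $T$ is lower semicontinuous on $X$, and $w$ depends continuously on $u_0$ in $C^\infty_{\rm loc}(\{0<t<T\})$.

**(F3) Zeros** (Angenent [1]). Suppose $m(R,t)\ne2$ for $t_0\le t<T$. By (2.2), the number of zeros of $m(\cdot,t)-2$ in $(0,R)$ is finite and nonincreasing for $t>t_0$, and it drops at each multiple zero. For $t$ close to $T$, the zeros are therefore simple and form finitely many disjoint smooth curves.

### The slope equation

Define
$$z=\frac{r^2}2,\qquad q=\frac1w,\qquad p=q_z,\qquad s=2-mp .$$
Smooth radial functions are smooth in $z\ge0$. We have
$$m=2z/q,\qquad m_z=sw,\qquad u=w(d-mp).$$
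Both $m$ and $p$ are invariant under parabolic scaling. The solution $u_T$ corresponds to
$$q_T=\tfrac{d-2}2(T-t)+\tfrac z2,\qquad p\equiv\tfrac12,$$
and the singular equilibrium corresponds to $q=z$.

Equation (2.1) reads $w_t=2zw_{zz}+(d+2)w_z+2zww_z+dw^2$. Substituting $w=1/q$ gives
$$q_t=2zp_z+(d+2)p-d+mp(1-2p).\tag{2.3}$$
Let
$$\mathcal L=\partial_t-2z\partial_z^2-\bigl(d+4+m(1-4p)\bigr)\partial_z .$$
This is the radial heat operator of $\mathbb R^{d+4}$ with a smooth drift. The $z$-derivative of (2.3), equation (2.3) itself, and equation (2.2) give, respectively,
$$q\,\mathcal Lp=s\,p(1-2p),\tag{2.4}$$
$$q\,\mathcal L\log q=3mp^2-2p-d,\qquad q\,\mathcal Lm=s(2-4s)+(d-2)(m-2).\tag{2.5}$$

Put $c_0=2d+6$. Suppose $0\le p\le P$, $\frac12\le P\le1$ and $|s|\le2$. Then $m\ge(2-s)/P$, so $m-2\ge2(1-P)-2|s|$. Therefore
$$q\,\mathcal Lm\ge2(1-P)-c_0|s|.\tag{2.6}$$

A *parabolic maximum* of $f$ at $(z_0,t_0)$ is a local maximum relative to $\{z\ge0,\ t\le t_0\}$. If $f$ is smooth, then $\mathcal Lf\ge0$ there, also when $z_0=0$. The *parabolic boundary* of a rectangle $[0,R]\times[t_1,t_2]$ consists of the sides $t=t_1$ and $r=R$.

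Finally, put $h=q-z=q(1-m/2)$.

**Lemma 1.** *At a spatial local minimum of $h$ we have $h_t\ge2-m$. Consequently, if $u_0\in X$ and $m<c\le2$ for $0<t_0\le t<T$, then $T=\infty$. If $c<2$, then also $\|u(t)\|_\infty\to0$.*

*Proof.* At a minimum with $z>0$ we have $p=1$ and $p_z\ge0$. At a minimum with $z=0$ we have $p\ge1$ and $m=0$. In both cases (2.3) gives $h_t\ge2-m$.

If $u_0\in X$, then $h\to\infty$ as $r\to\infty$, uniformly in $t$. The minimum principle gives
$$q\ge h\ge\min h(\cdot,t_0)+(2-c)(t-t_0).$$
The minimum on the right is positive, and (F1) finishes the proof. ∎

## 3. The adjoint moment

We use two equilibria $\Phi$, each with an exponent $a$:
$$\Phi\equiv\frac1d,\quad a=\frac{d-2}{4d};\qquad\qquad \Phi=\Phi_0(y):=\frac4{2(d-2)+y^2},\quad a=\frac14 .$$
Let $\nu$ be the probability measure on $(0,\infty)$ proportional to $y^{d+1}e^{-ay^2}dy$. The next lemma is the argument of [16] in similarity variables. For $\Phi_0$ it gives a Gaussian blow-up criterion of the kind proved in [3].

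**Lemma 2.** *Let $u_0\geq0$ be bounded and radial, and let $0\le t_0<T$ and $\tau>0$. If $\int\bigl(\tau w(y\sqrt\tau,t_0)-\Phi(y)\bigr)d\nu>0$, then $T<t_0+\tau$.*

*Proof.* Suppose $T\ge t_0+\tau$. Then
$$V(y,\sigma)=\tau e^{-\sigma}\,w\bigl(y\sqrt{\tau e^{-\sigma}},\,t_0+\tau-\tau e^{-\sigma}\bigr)-\Phi(y)$$
is defined for all $\sigma\ge0$. Both $V$ and $yV_y$ are bounded, locally uniformly in $\sigma$, and
$$V_\sigma=LV+yVV_y+dV^2,\qquad LV=\Delta V-\tfrac y2V_y-V+y(\Phi V)_y+2d\Phi V .\tag{3.1}$$

In both cases $\int LV\,d\nu=\int V\,d\nu$. For $\Phi=1/d$, this holds because $L=\Delta-2ay\partial_y+1$. For $\Phi_0$, it follows by integration by parts from $(d-2+y^2/2)\Phi_0=2$.

Hence $A=\int V\,d\nu$ satisfies
$$A'=A+\int\Bigl(\frac{d-2}2+ay^2\Bigr)V^2d\nu\ge A+\frac{d-2}2A^2 .$$
Since $A(0)>0$, $A$ cannot stay finite for all $\sigma$. This is a contradiction. ∎

**Proof of Theorem C(1).** Let $\ell=\lim_{r\to\infty}w(r,0)$. Then $w(\cdot,0)\ge\ell$ and $w(\cdot,0)\not\equiv\ell$. If $\ell>0$, Lemma 2 with $\Phi=1/d$ and $\tau=1/(d\ell)$ gives $d\ell T<1$. This inequality is trivial if $\ell=0$.

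Choose $\ell'>\ell$ with $d\ell'T<1$, and then $b>0$ with $w(r,0)\le\ell'+br^{-d}$. The function
$$\bar w=\frac{\ell'+br^{-d}}{1-d\ell't}$$
solves (2.1) for $r>0$, with density $\bar u=d\ell'/(1-d\ell't)$. On each compact subinterval of $[0,T)$, the difference $D=w-\bar w$ is bounded above and is negative near $r=0$. It solves
$$D_t=\Delta D+rwD_r+(\bar u+dw)D,$$
where the drift grows at most linearly. The maximum principle gives $w\le\bar w$. Hence $u\le dw\le d\bar w$, which is bounded away from the origin up to time $T$. ∎

**Proof of Theorem B(1).** *Step 1: an a priori bound.* For $y\ge1$ we have $r^2w(ry,t)\ge y^{-d}m(r,t)$. Since $\Phi_0\le2$, Lemma 2 with $\tau=r^2$ gives a constant $C_0(d)$ such that
$$m(r,t)\le C_0\quad\text{whenever }r^2\le T-t.\tag{3.2}$$

*Step 2: a barrier.* The mass function solves
$$M_t=\mathcal NM:=M_{rr}+r^{-1}(r^{2-d}M-d+1)M_r.$$
Put $B=C_0+2$ and $n=B+1$. For $0<c\le\frac12$ and $\alpha>0$, define on $x\ge1$
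$$G(x)=Be^{-\alpha x}+cx^{d-2}-x^{-n},\qquad g=x^{2-d}G\le\frac Bx+\frac12 .$$
Then
$$\mathcal NG=c(d-2)x^{d-4}(g-2)+nx^{-n-2}(g-n-d)+B\alpha e^{-\alpha x}\Bigl(\alpha+\frac{d-1-g}x\Bigr).$$
The second term is at most $-x^{-n-2}$. For $x\ge B$, the first term is at most $-\frac c2x^{d-4}$. Fix $c$ so small that the sum of the first two terms is at most $-\frac c2x^{d-4}$ on $[1,B]$ as well, for every $\alpha$.

Next fix $\alpha$ so small that $G(1)\ge C_0$, $G\ge c$ on $[1,\infty)$, and $dB\alpha\le c/4$. The third term is then at most $dB\alpha/x$. As $d\ge3$, we obtain $\mathcal NG\le-c/(4x)$.

Also $(d-2)G-xG'\le B(d-2+\alpha x)e^{-\alpha x}\le C/x$. So there is $\theta=\theta(d)\in(0,\frac12]$ with
$$\mathcal NG+\theta\bigl((d-2)G-xG'\bigr)\le0 .$$
For $\rho(t)=\sqrt{2\theta(\tau-t)}$, this says that $\bar M=\rho^{d-2}G(r/\rho)$ is a supersolution in the region $r\ge\rho(t)$, $t<\tau$.

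*Step 3: comparison.* Define $\tau_*$ by $c(2\theta\tau_*)^{(d-2)/2}=\mu$. Suppose $T>\tau_*$, and let $\tau\in[\tau_*,T)$. Then $M\le\bar M$ at $t=0$, for large $r$, and on $r=\rho(t)$ by (3.2). So $M\le\bar M$ throughout the region.

Letting $t\to\tau$ gives $m(\cdot,\tau)\le c<1$. This holds for every $\tau\in[\tau_*,T)$, and Lemma 1 finishes the proof. ∎

## 4. Maximum principles for the slope

In this section $w$ is any smooth positive local solution of (2.1). Put
$$\kappa=\min\{p,\,2/m\},$$
with $\kappa=p$ at $r=0$. For $0<\gamma<\frac14$, let $\beta=\gamma/(2c_0)$ and
$$\kappa_\gamma=\min\Bigl\{\frac{p+2\beta}{1+\beta m},\ \frac2m\Bigr\}.$$
The first entry is a convex combination of $p$ and $2/m$. Hence $\kappa\le\kappa_\gamma\le\kappa+\gamma$ wherever $p\ge0$.

**Lemma 3.** *The function $\kappa_\gamma$ has no parabolic maximum with value $P\in[\frac12+\gamma,\,1-\gamma]$.*

*Proof.* Set
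$$H=q-Pz,\qquad J=p-P+\beta(2-Pm)=H_z+2\beta wH .$$
Then $\kappa_\gamma>P$ exactly where $H>0$ and $J>0$. We first show that
$$\mathcal LJ<0\quad\text{wherever }J=0\le H.\tag{4.1}$$
At such a point $b=2-Pm$ lies in $[0,2]$. Moreover $p=P-\beta b\in[\frac12+\frac\gamma2,P]$ and $s=b(1+\beta m)\in[0,2]$. By (2.4) and (2.6),
$$q\,\mathcal LJ\le-\tfrac\gamma2s+\beta c_0s-2\beta P(1-P)<0 .$$

Now suppose $(z,t)$ is a parabolic maximum with value $P$. Then $H,J\ge0$ and $HJ=0$ there. If $H=0<J$, then $H_z>0$, so both functions are positive just to the right of $z$. If $J=0<H$, then $J$ has a parabolic maximum, contrary to (4.1).

It remains to treat $H=J=0$. In this case $z>0$, $H_z=0$, $mp=2$ and $J_z=p_z$. By (2.3),
$$H_t=2zJ_z-(d-2)(1-P).$$
If $J$ were positive on an interval immediately to the right of $z$, then $H$ would be too, because $H_z+2\beta wH=J$. Hence $J_z\le0$, and $J_{zz}\le0$ if $J_z=0$. In particular $H_t<0$.

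- If $J_z<0$, then $H,J>0$ at $(z-\Lambda\eta,\,t-\eta)$, for large fixed $\Lambda$ and small $\eta>0$.
- If $J_z=0$, then (4.1) gives $J_t<0$, so $H,J>0$ at $(z,t-\eta)$.

Both cases contradict maximality. ∎

**Lemma 4.** *Let $0<\varepsilon<\frac12\le P_0<1$. If $p>\varepsilon$ on the parabolic boundary of a rectangle, then $p>\varepsilon$ and $m<2/\varepsilon$ in the rectangle. If in addition $\kappa\le P_0$ on the parabolic boundary, then $\kappa\le P_0$ in the rectangle.*

*Proof.* As long as $p\ge\varepsilon$, we have $q>\varepsilon z$, that is, $m<2/\varepsilon$. At a first point where $p=\varepsilon$ we would have $s>0$. Then $\mathcal Lp>0$ by (2.4), which is impossible at a parabolic minimum.

Suppose $\kappa>P$ somewhere, with $P_0<P<1$. Choose $\gamma$ so small that $P_0+\gamma<P\le1-\gamma$. A first point where $\kappa_\gamma=P$ then contradicts Lemma 3. ∎

The bound $p>\varepsilon$ is the estimate of Friedman–McLeod type [8] used in [20]. The next lemma will improve it to the sharp value $\frac12$.

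**Lemma 5.** *Let $0<\varepsilon<\frac12$ and $K=2(d+5)$. Choose $\delta>0$ with $\delta Kc_0\le\varepsilon^2$ and $3\delta(1+2K)^2\le\varepsilon$. Then*
$$F=\log\bigl|p-\tfrac12\bigr|-\delta(\log q+Km)$$
*has no parabolic maximum at a point where $\varepsilon\le p\le\frac34$, $p\ne\frac12$ and $s\ge-\delta/2$.*

*Proof.* At such a maximum, $|s|\le2$ and $m=(2-s)/p\le3/\varepsilon$. Either $z=0$, or $q\,\partial_z\log|p-\frac12|=\delta(p+Ks)$. By (2.4), (2.5), and (2.6) with $P=\frac34$,
$$\begin{aligned}
q\,\mathcal LF&=-2sp+\delta^2m(p+Ks)^2-\delta\,q\,\mathcal L(\log q+Km)\\
&\le-2sp+\delta-\delta\bigl(3-Kc_0|s|\bigr)\\
&\le-2sp+\varepsilon|s|-2\delta .
\end{aligned}$$
The last expression is at most $-2\delta$ if $s\ge0$, and at most $2|s|-2\delta<0$ if $s<0$. This contradicts $\mathcal LF\ge0$. ∎

## 5. The singular equilibrium selects the profile

A **singular patch** is a smooth positive solution of (2.1) on $Q=[0,R]\times[t_0,T)$, with $T<\infty$, such that:

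- $u\ge0$, and $w(0,\cdot)$ is unbounded;
- $w$ extends smoothly to $\overline Q\setminus\{(0,T)\}$, with $w>0$ and $p>0$ on that set.

Every solution in Theorem C restricts to a singular patch, for any $t_0\in(0,T)$ and any radius $R$ inside the domain. The extension exists by Theorem C(1), or by mass conservation in a ball. Positivity of $w$ and $p$ follows from the strong maximum principle for (2.1) and (2.4). Here $p\equiv0$ on an initial time interval is excluded in $\mathbb R^d$ because $u_0$ is nonconstant, and in a ball by mass conservation.

In a singular patch, Lemma 4 gives $p>\varepsilon$ and $m<2/\varepsilon$ for some $\varepsilon\in(0,\frac12)$. By (2.3),
$$q_t(0,t)=(d+2)p(0,t)-d\ge-d.\tag{5.1}$$
Since $\liminf_{t\to T}q(0,t)=0$, it follows that $q(0,t)\le d(T-t)$.

**Proposition 6.** *In a singular patch, $p\ge\frac12-Cq^\delta$ and $m\le4+Cr^{2\delta}$ for some $C,\delta>0$. In particular, Theorem C(2) holds.*

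*Proof.* Take $K,\delta,F$ from Lemma 5. The function $(\frac12-p)_+\,q^{-\delta}e^{-\delta Km}$ is bounded on the parabolic boundary of $Q$. Suppose that its maximum over some $Q\cap\{t\le\tau\}$ is positive and is attained at a point $(z_0,t)$ off that boundary. By Lemma 5, $s(z_0,t)<0$.

Since $s(0,t)=2$, there is a last zero $z_1<z_0$ of $s(\cdot,t)$. Use subscripts $0$ and $1$ for values at $z_0$ and $z_1$. Then $q_1<q_0$, and $m_1>m_0$ because $m_z=sw$. Also
$$p_0-p_1>\frac2{m_0}-\frac2{m_1}\ge\frac{\varepsilon^2}2(m_1-m_0).$$
Since $0<p_1<p_0<\frac12$, we obtain
$$F_1-F_0\ge2(p_0-p_1)-\delta K(m_1-m_0)>0,$$
contradicting maximality. As $m$ is bounded, the first estimate follows.

If $m(z,t)\ge2$, then $q(\cdot,t)\le z$ on $[0,z]$. Integrating the first estimate gives $q(z,t)\ge z(\frac12-Cz^\delta)$. Together with $m<2/\varepsilon$, this proves the second estimate. ∎

**Proposition 7.** *If a singular patch has $\kappa<1$ on the parabolic boundary of $\overline Q$, then it satisfies (1.2).*

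*Proof.* By Lemma 4, $\kappa\le P_0<1$ in $Q$. Thus $p<1$ where $m\le2$. Where $m>2$, the condition $u\ge0$ gives $p\le d/m$. Hence
$$\varepsilon<p\le d/2,\qquad q\le d(T-t)+dz/2 .\tag{5.2}$$

*Step 1: rescaled limits.* Take $(r_k,t_k)\to(0,T)$ in $Q$. Put $q_k=q(r_k,t_k)\to0$ and
$$w_k(r,t)=q_k\,w(\sqrt{q_k}\,r,\ t_k+q_kt),\qquad \bar r_k=r_k/\sqrt{q_k}=\sqrt{m(r_k,t_k)} .$$
Then $w_k(\bar r_k,0)=1$, and $\bar r_k\to\bar r$ along a subsequence.

The functions $w_k$ are uniformly bounded in a fixed backward neighbourhood of $(\bar r,0)$. If $\bar r>0$, this follows from $m<2/\varepsilon$. If $\bar r=0$, then $w_k(0,0)\to1$ by (5.2), the functions $1/w_k(0,\cdot)$ are uniformly Lipschitz by (5.1), and $w_k$ decreases in $r$.

By interior estimates, a subsequence converges smoothly in a smaller backward neighbourhood to a positive solution. By Proposition 6, every such limit has $p\ge\frac12$ and $m\le4$.

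*Step 2: $p\to\frac12$.* Let $\gamma$ be small, with $P_0+2\gamma\le1$. Put
$$P=\limsup_{(r,t)\to(0,T)}\kappa_\gamma\le1-\gamma.$$
Rescale along a sequence that realizes $P$. In the limit, $\kappa_\gamma$ has a parabolic maximum with value $P$. Lemma 3 gives $P<\frac12+\gamma$. Letting $\gamma\to0$ gives $\limsup\kappa\le\frac12$.

So every rescaled limit has $\kappa\equiv\frac12$. At each of its points, either $p=\frac12$ or $m=4$. In the second case $m$ is maximal, so $s=0$, and again $p=\frac12$. Therefore $p\to\frac12$ as $(r,t)\to(0,T)$. By Proposition 6, also $\liminf s\ge0$.

*Step 3: the rate.* On a smaller rectangle $[0,R']\times[t',T)$, Lemma 5 now applies at every point with $p\ne\frac12$. So $|p-\frac12|\,q^{-\delta}e^{-\delta Km}$ is bounded by its supremum on the parabolic boundary. This gives $|p-\frac12|\le Cq^\delta$.

Integrating (5.1) from $t$ to $T$, and then $q_z=p$ from $0$ to $z$, gives
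$$q=q_T\bigl(1+O((r^2+T-t)^\delta)\bigr).$$
Finally $u=w(d-mp)$, and $d-mp\ge d-2>0$ for the explicit solution. This proves (1.2). ∎

We also need a converse. For any radial solution with fundamental blow-up,
$$p\to\tfrac12\ \text{ as }(r,t)\to(0,T),\qquad m(r,T)\to4\ \text{ as }r\to0.\tag{5.3}$$
Indeed, integration gives $q/q_T\to1$, which implies the second limit. For the first, rescale as in Step 1 with $q_k=q_T(r_k,t_k)$. Along a subsequence, $w_k$ converges uniformly in a backward neighbourhood of $(\bar r,0)$ to a time translate of the explicit solution, which is regular there. By interior estimates the convergence is smooth, so $p(r_k,t_k)\to\frac12$.

**Theorem 8.** *A singular patch is fundamental if and only if there are $\rho\in(0,R]$ and $t_1<T$ with the following property.*

**(P)** *We have $m(\rho,t)>2$ for $t_1\le t\le T$. For $t_1\le t<T$, the function $m(\cdot,t)-2$ has exactly one zero in $(0,\rho)$, and this zero is simple.*

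*Proof.* If the patch is fundamental, (5.3) gives $h_z=p-1<0$ near $(0,T)$, and $m(\rho,T)>2$ for small $\rho$. This implies (P).

Assume (P), and let $\zeta(t)$ be the $z$-coordinate of the zero. Then $h>0$ for $z<\zeta(t)$, and $p<1$ at $z=\zeta(t)$. Put
$$S=\{(z,t):\ t_1\le t<T,\ \ 0\le z\le\zeta(t),\ \ p\ge1\}.$$
On $S$ we have $z<\zeta(t)$, $h>0$ and $m<2$.

We claim that for $\tau<T$, the minimum of $h$ on the compact set $S\cap\{t\le\tau\}$ cannot be attained at a point $(z,t)$ with $t>t_1$.

If $p>1$ at such a point, then $h_z>0$ forces $z=0$. Then $h_t>0$ by (5.1), which contradicts minimality. So $p=1$, and by (2.3) and (2.4),
$$h_z=0,\qquad h_t=2zp_z+2-m,\qquad \mathcal Lp=-w(2-m)<0 .$$

- If $p_z>0$, the points $(z+\Lambda\eta,\,t-\eta)$ lie in $S$ and have smaller $h$, for large fixed $\Lambda$ and small $\eta>0$.
- If $p_z\le0$ and $z=0$, then $p_t<0<h_t$. The points $(z,t-\eta)$ lie in $S$ and have smaller $h$.
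- If $p_z\le0$ and $z>0$, then $p$ cannot exceed $1$ throughout an interval immediately to the left of $z$, since $h$ would be smaller there. Hence $p_z=0$ and $p_{zz}\le0$. Again $p_t<0<h_t$, and we conclude as in the previous case.

This proves the claim. Thus $h\ge c$ on $S$ for some $c>0$.

If the slice of $S$ at time $t$ is nonempty, with least element $z'$, then $q(0,t)=h(0,t)\ge h(z',t)\ge c$. Since $q(0,t)\to0$, the slice is empty at some time $t_2$.

At time $t_2$ we have $p<1$ for $z\le\zeta(t_2)$, and $m>2$ from there up to $r=\rho$. So $\kappa<1$ on the parabolic boundary of $[0,\rho]\times[t_2,T]$, and Proposition 7 applies. ∎

**Proof of Theorem C(3).** Restrict the solution to a singular patch.

Suppose first that $m\le2$ in $Q$. The strong maximum principle gives $m<2$ on $(0,R)\times(t_0,T]$. Then $h$ has a positive minimum on the parabolic boundary of a smaller rectangle. By the first assertion of Lemma 1, this minimum bounds $h$ from below inside the rectangle. That contradicts $q(0,t)\to0$.

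So $m>2$ somewhere. Since $m_t\ge0$, there is $R'$ with $m(R',t)>2$ for all $t$ near $T$. By (F3), from some time $t_1$ on, the zeros of $m-2$ in $(0,R')$ form disjoint curves of simple zeros. Choose $\rho$ just to the right of the first zero at time $t_1$. Then $m(\rho,t)\ge m(\rho,t_1)>2$ for $t\ge t_1$, so no curve crosses $r=\rho$. Hence (P) holds, and Theorem 8 applies. ∎

**Proof of Theorem B(2).** Let $u_0\in X$ have fundamental blow-up. By (5.3), there are $\rho>0$ and $t_1\in[T/2,T)$ such that
$$0.45<p<0.55\ \text{ on }[0,\rho]\times[t_1,T),\qquad 2/m(\rho,t)<0.55\ \text{ on }[t_1,T).\tag{5.4}$$
Proposition 7 gives (1.2).

For openness, consider $\tilde u_0\in X$ with at most twice the mass of $u_0$. By (F1), the derivatives of $\tilde w$ at $r=\rho$ are bounded for $T/2\le t<\tilde T$, uniformly in $\tilde u_0$. So there is $\sigma>0$, independent of $\tilde u_0$, with the following property. If $\tilde w$ satisfies the inequalities (5.4) at one time $t_2\ge T/2$, then
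$$\tilde p(\rho,t)>0.42,\qquad 2/\tilde m(\rho,t)<0.58\qquad\text{for }t_2\le t<\min\{\tilde T,\,t_2+\sigma\}.$$

Fix $t_2\in[t_1,T)$ with $q(0,t_2)<\sigma/10$. If $\tilde u_0$ is close to $u_0$, then (F2) shows that $\tilde T>t_2$, that $\tilde w$ satisfies (5.4) at time $t_2$, and that $\tilde q(0,t_2)<\sigma/10$.

By Lemma 4, $\tilde p>0.42$ and $\tilde\kappa\le0.58$ for $r\le\rho$ during the time interval above. By (5.1),
$$\tilde q_t(0,t)\le0.58(d+2)-d\le-\tfrac1{10}.$$
Since $\tilde q>0$, this forces $\tilde T<t_2+\sigma$. Thus $\tilde w$ is a singular patch on $[0,\rho]\times[t_2,\tilde T)$, and it is fundamental by Proposition 7. ∎

## 6. Ordered data

Let $u_0\in X_\downarrow$ have $T<\infty$. Since $m\le\mu r^{2-d}$, (F3) applies with a large $R$. So on some interval $t_1\le t<T$, the zeros of $m-2$ are simple and form curves $r_1(t)<\dots<r_{2k}(t)$. By Lemma 1, $k\ge1$. Put
$$\Omega=\{(r,t)\in(0,\infty)\times[0,T):m>2\},\qquad \Sigma=\{r_1(t)<r<r_2(t),\ t_1\le t<T\}.$$
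The **core** $\mathcal C(u_0)$ is the connected component of $\Omega$ containing $\Sigma$. It is path connected and relatively open in $(0,\infty)\times[0,\infty)$.

**Lemma 9.** *The core contains a point $(r,0)$ such that $r$ is a local maximum point of $m(\cdot,0)$. Moreover, $\mathcal C(u_0)\cap\{t\ge t_1\}=\Sigma$.*

*Proof.* On $[0,\tau]$ with $\tau<T$, (2.2) is a linear equation for $m-2$ with bounded zeroth-order coefficient. The set $\Omega\cap\{t\le\tau\}$ is bounded and stays away from $r=0$.

If the core did not meet $t=0$, then $m-2$ would vanish on the parabolic boundary of $\mathcal C(u_0)\cap\{t\le\tau\}$, contrary to the maximum principle. So the core contains a component of $\{m(\cdot,0)>2\}$, and this interval contains a local maximum point.

Suppose the core meets another band $\{r_{2j-1}(t)<r<r_{2j}(t)\}$ with $j>1$. Join that band to $\Sigma$ by a path in $\Omega\cap\{t>0\}$. Prolong both ends within their bands to a time $\tau$ later than every point of the path. We obtain a simple arc in $\Omega$ that meets $t=\tau$ only at its endpoints, one in each band.

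Together with the segment between its endpoints, this arc bounds a Jordan domain in $\{r>0,\ 0<t<\tau\}$. Since $m>2$ on the arc, the maximum principle gives $m\ge2$ on the segment. But $m<2$ between $r_2(\tau)$ and $r_3(\tau)$, a contradiction. ∎

**Lemma 10.** *Let $u_0\preceq\tilde u_0$ be distinct elements of $X_\downarrow$, with $T<\infty$. Then $\tilde T<T$. If $\tilde u_0\in\mathcal E$, then $\mathcal C(u_0)\cap\mathcal C(\tilde u_0)=\emptyset$.*

*Proof.* Comparison gives $\tilde T\le T$. Suppose $\tilde T=T$. By strong comparison, $\tilde w-w$ has a positive minimum on the parabolic boundary of $[0,1]\times[T/2,T]$. For small $\eta>0$, uniform continuity gives
$$w(r,t+\eta)\le\tilde w(r,t)$$
on the parabolic boundary of $[0,1]\times[T/2,T-\eta)$. The inequality then holds inside. So $\tilde T\le T-\eta$, a contradiction.

Now suppose the cores share a point. Follow a path in $\mathcal C(u_0)$ from that point to a point with $t>\tilde T$. Let $(\rho,\tilde T)$ be its first point at time $\tilde T$. Since $\tilde m\ge m$, the part of the path before that point lies in $\mathcal C(\tilde u_0)$.

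We have $m\ge2+\eta$ on a small rectangle centred at $(\rho,\tilde T)$, for some $\eta>0$. The part of this rectangle with $t<\tilde T$ is connected, meets the path, and has $\tilde m\ge2+\eta$. It therefore lies in $\mathcal C(\tilde u_0)$.

By Lemma 9, $\tilde r_1(t)<\rho<\tilde r_2(t)$ for $t$ near $\tilde T$. Also $\tilde m(\rho,\tilde T)\ge2+\eta$. Thus $\tilde w$ satisfies (P), and $\tilde u_0\in\mathcal F$ by Theorem 8. ∎

**Proof of Theorem A.**

*Part 2.* By Lemma 10, the cores of a totally ordered subset of $\mathcal E$ are pairwise disjoint. They are nonempty and relatively open, so there are at most countably many.

*Part 1.* The set $\mathcal F$ is open by Theorem B(2). The set $\mathcal G$ is open by Theorem B(1) and the lower semicontinuity of $T$. If $u_0\in\mathcal E$, then $\lambda u_0$ blows up for every $\lambda>1$. By part 2, it lies in $\mathcal F$ for all but countably many such $\lambda$. Hence $u_0\in\overline{\mathcal F}$.

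*Part 3.* Comparison with spatially constant solutions gives $T\ge1/\|u_0\|_\infty$. With Theorem B(1), this shows that $\lambda\varphi\in\mathcal G$ for small $\lambda$. Lemma 2 gives blow-up for large $\lambda$. By comparison and the openness of $\mathcal G$, the global amplitudes form an interval $(0,\lambda^*)$. Since $\mathcal F$ is also open, $\lambda^*\varphi\in\mathcal E$.

Put $m_\varphi(r)=r^{2-d}\int_0^r\varphi\,\xi^{d-1}d\xi$. By Lemma 9, the core of each exceptional multiple of $\varphi$ contains a point $(r,0)$ with $r$ a local maximum point of $m_\varphi$. These cores are disjoint, so there are at most $N$ of them.

*Part 4.* In the sense of distributions,
$$(r^{d-1}m_\varphi')'=r^{d-2}(r^2\varphi)'.$$
If $\varphi$ is log-concave, then $r^2\varphi$ is strictly log-concave where it is positive. So $r^{d-1}m_\varphi'$ first increases from $0$ and then decreases to a negative limit. The decrease is strict within the support of $\varphi$, with a possible downward jump at its edge. Hence $m_\varphi$ has exactly one local maximum point, and $\lambda^*$ is the only exceptional amplitude. ∎

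## 7. The spectral hypothesis

Let $L$ be the operator (3.1) with $\Phi=\Phi_0$, acting on radial functions in $L^2(\mathbb R^{d+2},\Phi_0^{-2}e^{-|y|^2/4}dy)$. It is conjugate to the negative of a Schrödinger operator whose smooth potential is asymptotic to $|y|^2/16$. So it is essentially self-adjoint on smooth compactly supported radial functions, and it has compact resolvent.

Collot and Zhang [7, Theorem 1.1] state the stability of $u_T$ under small radial $L^\infty$ perturbations. For $d\ge4$ they assume that $L$ has exactly one nonnegative eigenvalue, for which they report numerical evidence from [4]; see also [11, Appendix B]. The linearized slope equation verifies this assumption.

**Proposition 11.** *For every $d\ge3$, the only nonnegative eigenvalue of $L$ is the simple eigenvalue $1$.*

*Proof.* Let $z=y^2/2$ and $m_0=2z\Phi_0=4z/(d-2+z)$, so that $m_0'>0$. Put $\omega=z^{d/2}e^{-z/2}\Phi_0^2$. A direct computation gives $L(\Phi_0^2g)=\Phi_0^2(\mathcal Ag+g)$, where
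$$\mathcal Ag=2zg''+(d+2-z-m_0)g'=\omega^{-1}(2z\omega g')'$$
acts in $L^2(\omega\,dz)$. Differentiating gives
$$(\mathcal Ag)'=(2z\omega)^{-1}(4z^2\omega g'')'-(1+m_0')g' .$$
For $g\in C_c^\infty([0,\infty))$, two integrations by parts yield
$$\int(\mathcal Ag)^2\omega\,dz=\int4z^2(g'')^2\omega\,dz+\int2z(1+m_0')(g')^2\omega\,dz .$$
Drop the first term on the right. The resulting inequality extends by density to the domain of $\mathcal A$.

Let $\mathcal Ag=-\lambda g$, with $g$ nonconstant and normalized. Then $\lambda=\int2z(g')^2\omega\,dz>0$, and the inequality gives $\lambda^2>\lambda$. So the corresponding eigenvalue $1-\lambda$ of $L$ is negative. Constant $g$ gives the simple eigenvalue $1$. ∎
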